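\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dpar}{\dim_{\mathrm{par}}}

\begin{document}

\title{Singularities of the temperature in the\\ two-phase Stefan problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider bounded weak solutions of the two-phase Stefan problem
\begin{equation}\label{pro}
\partial_t\big(c_+u^+-c_-u^--\chi\big)=\Delta u
\end{equation}
in $n\ge2$ space dimensions. The temperature $u$ is shown to be H\"older continuous at every point outside a set of parabolic dimension at most $n-2$. The points where its oscillation at scale $r$ fails to be $o(|\log r|^{-\gamma})$ form a set of dimension at most $n-2-2/\gamma$. All of these bounds are attained.
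\end{abstract}

\section{Introduction}

Equation \eqref{pro} governs the temperature of a material which melts and freezes at $u=0$. The constants $c_\pm>0$ are the normalized heat capacities, and $\chi$ is the fraction of ice:
\[
0\le\chi\le1,\qquad \chi=0\ \text{ on }\{u>0\},\qquad \chi=1\ \text{ on }\{u<0\}.
\]
The case $u\ge0$ is the one-phase problem. By a \emph{solution} we mean a distributional solution such that $u$ is bounded and continuous and $\nabla u\in L^2_{\rm loc}$.

The continuity of weak solutions is a theorem of Caffarelli and Evans \cite{CE} and of DiBenedetto \cite{DB}. H\"older continuity, however, can fail when $n\ge2$. In this paper we determine how large the set is on which it can fail, and how large the set is on which a given logarithmic rate can occur.

\subsection{The classical theory}

For $z=(x,t)$ let $Q_r(z)=B_r(x)\times(t-r^2,t+r^2)$. In the one-phase problem with $n\ge3$, Caffarelli and Friedman \cite{CF} proved that $\osc_{Q_r}u\le C|\log r|^{-\gamma}$ for every $\gamma<2/(n-2)$. For two phases, Baroni, Kuusi and Urbano \cite{BKU} obtained $\gamma=2/(n+2)$. In the plane, Liao \cite{L} found the better modulus $\exp(-c|\log r|^{1/2})$; see \cite{GLU} for extensions and further history. These estimates treat all points alike.

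Logarithms do occur. Herrero and Vel\'azquez \cite{HV} constructed balls of ice whose radius at time $\tau$ before extinction is
\begin{equation}\label{disc}
\lambda(\tau)=\tau^{1/2}\exp\Big(-\big(2^{-1/2}+o(1)\big)|\log\tau|^{1/2}\Big)\qquad\text{if }n=2,
\end{equation}
and is of order $\tau^{1/2}/|\log\tau|$ if $n=3$; see also \cite{HR,Z}. The temperature is not H\"older continuous at the point where such a ball disappears.

For one-phase solutions with pure ice, the Duvaut transform \cite{Du} leads to the parabolic obstacle problem, and much is known about singularities. Figalli, Ros-Oton and Serra \cite{FRS} showed that the singular set of the free boundary has parabolic dimension at most $n-1$. Fioravanti, Ros-Oton and Torres-Latorre \cite{FRT} obtained extinction rates without symmetry. This theory does not apply to \eqref{pro}, where water may freeze again and $\chi$ may be an arbitrary measurable function on $\{u=0\}$. For two phases, Kriventsov and Weiss \cite{KW} have recently classified the singularities of radial solutions. We are not aware of any sharp result on the size of the singularities of general solutions.

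\subsection{Singular points: the dimension theory}

Let $\dpar$ be the Hausdorff dimension for the distance $|x-x'|+|t-t'|^{1/2}$, so that space-time has dimension $n+2$. For $\gamma>0$ define
\begin{align*}
\Sigma&=\Big\{z:\ \limsup_{r\to0}\,r^{-\alpha}\osc_{Q_r(z)}u=\infty\ \text{ for every }\alpha>0\Big\},\\
\Sigma_\gamma&=\Big\{z:\ \limsup_{r\to0}\,|\log r|^{\gamma}\osc_{Q_r(z)}u>0\Big\}\subset\Sigma .
\end{align*}

\begin{thm}\label{main}
Every solution of \eqref{pro} satisfies
\[
\dpar\Sigma\le n-2,\qquad \dpar\Sigma_\gamma\le n-2-\frac2\gamma\quad\text{for all }\gamma>0,
\]
where a negative bound means that the set is empty.
\end{thm}

No symmetry, monotonicity in time or regularity of the free boundary is assumed. The theorem follows from an estimate at a single scale. For a solution in $Q_2$, let
\[
S(r,m)=\Big\{z\in Q_1:\ \osc_{Q_r(z)}u\ge m\Big\},
\]
and let $\NN(r,m)$ be the largest number of disjoint cylinders $Q_r(z)$ with $z\in S(r,m)$.

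\begin{thm}\label{count}
Let $u$ solve \eqref{pro} in $Q_2$ with $|u|\le M$, and let $\beta\ge0$, $\eps>0$. There are $\alpha,r_0>0$, depending only on $n,c_\pm,M,\beta,\eps$, such that if $0<r\le r_0$, $0<m\le1/2$ and
\begin{equation}\label{hyp}
m^{-\beta/2}\log\frac1m\le\alpha\log\frac1r,
\end{equation}
then $\NN(r,m)\le r^{-(n-2-\beta)-\eps}$.
\end{thm}

One may take $m=r^\alpha$ when $\beta=0$, and $m=|\log r|^{-\gamma}$ when $\beta<2/\gamma$. In the degenerate range $\beta>n-2$ the count is zero, which gives the modulus of \cite{CF} for two phases. The case $\beta=0$ has the following consequence in the physical dimensions.

\begin{cor}\label{times}
Let $u$ solve \eqref{pro} in $Q_2$. The set of $t\in(-1,1)$ for which $u(\cdot,t)$ is not H\"older continuous in $B_1$ has Hausdorff dimension $0$ if $n=2$, and at most $1/2$ if $n=3$.
\end{cor}

Theorem \ref{main} cannot be improved for any value of $\gamma$, even for one phase.

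\begin{thm}\label{sharp}
For $n\ge2$ there is a nonnegative solution with $\dpar\Sigma=n-2$. For $n\ge3$ and every $\gamma\ge2/(n-2)$ there is a nonnegative solution with $\dpar\Sigma_\gamma=n-2-2/\gamma$. In both cases the set is nonempty.
\end{thm}

Our use of a projection parallels an idea of Indrei, Minne and Nurbekyan \cite{INM}, who built on \cite{ALS}. To study $\Delta u=f(x,u)$ with a jump in $f$, they project the rescaled solution onto the quadratic harmonic polynomials, which are the harmonic functions left invariant by the scaling. They then differentiate in the scale and obtain an exact identity in which the jump has a sign.

For \eqref{pro} the scaling is $u(rx,r^2t)$, and the invariant caloric functions are the constants. We project $u^+$ onto the constants in a Gaussian $L^2$ space. The derivative of this projection is the Gaussian mass of the ice that is melting. At a point of $S(r,m)$ the projection has little room to decrease, so it dominates $u^+$ at most scales. At those scales the ice has small capacity.

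The exponent can be guessed as follows. A grain of ice which survives for a time $R^2$ at temperature $m$ has radius at least $cR\sqrt m$. A $d$-dimensional family of such grains has relative capacity $m^{(n-2-d)/2}$, and the projection loses this fraction of itself at each dyadic scale. This suggests $m\approx|\log r|^{-2/(n-2-d)}$. In \S3 we prove the upper bound by counting good and bad scales, in the spirit of Cheeger and Naber \cite{CN}. In \S4 we let the projection itself prescribe the size of the grains, and this produces the examples. Capacity was used to study the modulus of continuity in \cite{L,GLU}, and the Gaussian quantities below go back to Caffarelli \cite{C} and Poon \cite{P}.

\section{Technical tools}

In this section and the next, $u$ solves \eqref{pro} in $Q_2$ and $|u|\le M$. The constants $c,C>0$ depend only on $n,c_\pm,M$. The equation is invariant under parabolic dilations and under
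\[
(u,\chi,c_+,c_-)\mapsto(-u,1-\chi,c_-,c_+),
\]
so each statement about $u^+$ has a counterpart for $u^-$. We first collect some standard identities.

\begin{lem}\label{basic}
\begin{itemize}
\item[i.] $\mu^\pm:=(\Delta-c_\pm\partial_t)u^\pm$ are nonnegative Radon measures, and $\partial_t\chi=\mu^--\mu^+$;
\item[ii.] $(\Delta-c_\pm\partial_t)(u^\pm)^2=2|\nabla u^\pm|^2$;
\item[iii.] for $|k|\le M$ and $\varphi\in C_c^\infty(Q_2)$, the function $w=\varphi\,(u-k)^+$ satisfies
\[
\esssup_t\int w^2\,dx+\iint|\nabla w|^2\le C\iint_{\{u>k\}}\big(|\nabla\varphi|^2+|\varphi\,\partial_t\varphi|\big).
\]
\end{itemize}
\end{lem}

\begin{proof}
Let $e=c_+u^+-c_-u^--\chi$. Then $u=\Theta(e)$ with $\Theta$ Lipschitz and nondecreasing. If $f$ is Lipschitz and nondecreasing and $F'=f\circ\Theta$, we claim that
\begin{equation}\label{chain}
\partial_tF(e)=\operatorname{div}\big(f(u)\nabla u\big)-f'(u)|\nabla u|^2 .
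\end{equation}
Indeed, $F$ is convex, so
\[
F(e(t+h))-F(e(t))\ge f(u(t))\big(e(t+h)-e(t)\big)=f(u(t))\operatorname{div}\int_t^{t+h}\nabla u .
\]
Integrate against a nonnegative test function and divide by $h$. The limits $h\to0^+$ and $h\to0^-$ give the two inequalities in \eqref{chain}.

Taking $f(s)=\min(s^+/\eta,1)$ and letting $\eta\to0$ gives $\mu^+\ge0$. The formula for $\partial_t\chi$ is a restatement of \eqref{pro}. The choice $f(s)=2s^+$ gives ii. For $f(s)=(s-k)^+$ we can normalize $F$ so that $c\,((u-k)^+)^2\le F(e)\le C(u-k)^+$, and testing \eqref{chain} with $\varphi^2$ gives iii.
\end{proof}

Thus $\mu^+$ measures melting and $\mu^-$ measures freezing. Since $u$ is continuous, neither measure charges a time slice. The next lemma is a crude form of the De Giorgi lemma in \cite{CE,DB}.

\begin{lem}\label{dg}
Let $Q_{2r}(z)\subset Q_2$, $k\in\RR$ and $0<m\le1$. If $|\{u>k\}\cap Q_{2r}(z)|\le c\,(mr)^{n+2}$, then $u\le k+m$ in $Q_r(z)$.
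\end{lem}

\begin{proof}
We may assume $r=1$, $z=0$ and $|k|\le M$. Let $k_j=k+m(1-2^{-j})$ and $a_j=|\{u>k_j\}\cap Q_{1+2^{-j}}|$. Lemma \ref{basic}.iii and the parabolic Sobolev inequality give
\[
(2^{-j-1}m)^{2+4/n}\,a_{j+1}\le C(4^ja_j)^{1+2/n}.
\]
Hence $y_j=m^{-n-2}a_j$ satisfies $y_{j+1}\le C^{j+1}y_j^{1+2/n}$, and $y_j\to0$ if $y_0$ is small.
\end{proof}

It follows that a large oscillation of $u^+$ is accompanied by a definite amount of melting.

\begin{lem}\label{melt}
There is $C_1\ge4$ with the following property. If $0<m\le1$, $s=C_1r/m$, $Q_s(z)\Subset Q_2$ and $\osc_{Q_r(z)}u^+\ge m/2$, then
\[
\mu^+(Q_s(z))\ge c\,m^{n+5}r^n .
\]
\end{lem}

\begin{proof}
Let $h$ solve $c_+\partial_th=\Delta h$ in $Q_s(z)$, with $h=u^+$ on the parabolic boundary. Then $h-u^+\ge0$ is the Green potential of $\mu^+$, so
\begin{equation}\label{L1}
\iint_{Q_s(z)}(h-u^+)\le Cs^2\mu^+(Q_s(z)).
\end{equation}
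If $C_1$ is large, interior estimates give $|h-h(z)|\le m/20$ in $Q_{2r}(z)$. Consequently
\[
0\le\inf_{Q_r(z)}u^+\le h(z)+\frac m{20}-\frac m2 .
\]
So $k:=h(z)-m/10$ is positive, and $\inf_{Q_r(z)}u<k-m/4$. By Lemma \ref{dg} applied to $-u$, the set $\{u<k\}\cap Q_{2r}(z)$ has measure at least $c\,(mr)^{n+2}$. On this set $h-u^+\ge m/20$, and \eqref{L1} gives the result.
\end{proof}

We now define the projection. Let $G(x,\tau)=(4\pi\tau)^{-n/2}e^{-|x|^2/4\tau}$. Fix $\zeta\in C_c^\infty(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{3/2}$. For $z_0=(x_0,t_0)\in Q_{5/4}$ and $0<\tau\le1$, put
\[
U^\pm_\tau=\zeta\,u^\pm(\cdot,t_0-\tau),\qquad G^\pm_\tau=G(\cdot-x_0,\tau/c_\pm),
\]
and
\[
P^\pm(\tau)=\int U_\tau^\pm G_\tau^\pm,\quad
H^\pm(\tau)=\int (U_\tau^\pm)^2G_\tau^\pm,\quad
D^\pm(\tau)=\frac{2\tau}{c_\pm}\int|\nabla U_\tau^\pm|^2G_\tau^\pm .
\]
Thus $P^\pm(\tau)$ is the orthogonal projection of $U^\pm_\tau$ onto the constants in $L^2(G_\tau^\pm dx)$.

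\begin{lem}\label{proj}
For either sign, $H$ is locally absolutely continuous and
\begin{align}
P(\tau)&=u^\pm(z_0)+\frac1{c_\pm}\int_{\{t_0-\tau<t<t_0\}}\zeta\,G_{t_0-t}\,d\mu^\pm+O(e^{-c/\tau}),\label{Pid}\\
H'(\tau)&=\frac{D(\tau)}\tau+O(e^{-c/\tau}).\label{Hid}
\end{align}
Moreover, for a.e.\ $\tau$ with $H(\tau)>0$,
\begin{equation}\label{gauss}
\int(U_\tau-P)^2G_\tau=H-P^2\le D,\qquad
H\log\frac1{\int_{\{U_\tau>0\}}G_\tau}\le2D .
\end{equation}
\end{lem}

\begin{proof}
For a function $w$ with compact support in $x$ we have, in the sense of distributions,
\[
\frac d{d\tau}\int w(\cdot,t_0-\tau)\,G_\tau=\frac1{c_\pm}\int\big[(\Delta-c_\pm\partial_t)w\big](\cdot,t_0-\tau)\,G_\tau .
\]
Apply this to $w=\zeta u^\pm$ and $w=(\zeta u^\pm)^2$, and use Lemma \ref{basic}. The error terms contain a derivative of $\zeta$, so they are supported in $\{|x-x_0|\ge1/4\}$. After one integration by parts they contain no derivative of $u$, and hence they are $O(e^{-c/\tau})$. Since $P(0^+)=u^\pm(z_0)$, this proves \eqref{Pid} and \eqref{Hid}.

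The first inequality in \eqref{gauss} is the Gaussian Poincar\'e inequality. The second follows from the logarithmic Sobolev inequality $\int U_\tau^2\log(U_\tau^2/H)\,G_\tau\le2D$ of Gross \cite{G}, together with Jensen's inequality on $\{U_\tau>0\}$.
\end{proof}

Set $\Phi_{z_0}=D^+/H^+$. By \eqref{gauss}, this quotient controls the relative distance from $U^+_\tau$ to its projection. If $u(z_0)$ is not too small, then $\Phi_{z_0}$ is small at most scales, and this forces the other phase to be negligible.

\begin{lem}\label{hot}
Let $0<\eps\le1/4$. There is $\alpha_0\in(0,1/4]$ such that the following holds for all small $r$. If $r^{\alpha_0}\le m\le1/2$, $z_0\in Q_{9/8}$ and $u(z_0)\ge m/2$, then
\begin{itemize}
\item[i.] $H^+\ge m^2/8$ and $\big|(\log H^+)'-\Phi_{z_0}/\tau\big|\le1$ a.e.\ on $(0,r^\eps]$;
\item[ii.] $\displaystyle\int_0^{r^\eps}\Phi_{z_0}(\tau)\,\frac{d\tau}\tau\le C\log\frac1m$;
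\item[iii.] $u^-\le r^{n+2}$ in $Q_{8r^\eps}(z_0)$.
\end{itemize}
Here $\alpha_0$ and the smallness of $r$ depend only on $n,c_\pm,M,\eps$.
\end{lem}

\begin{proof}
For $\tau\le\tau_0:=r^\eps$, the errors in Lemma \ref{proj} are bounded by $E=Ce^{-c/\tau_0}$, which is smaller than any power of $r$. Since $H^+(0^+)\ge m^2/4$, part i follows from \eqref{Hid}. Integrating it and using $H^+\le M^2$ gives ii.

For iii, let $\eta>0$ and $\tau_1=256\,r^{2\eps}$. By ii, the set $\{\tau\le\tau_0:\Phi_{z_0}>\eta\}$ has $d\tau/\tau$-measure at most $C\alpha_0\eta^{-1}\log(1/r)$. If $\alpha_0\le c\,\eps\eta$ and $r$ is small, the set
\[
T=\{\tau\in(\tau_1,\tau_0):\ \Phi_{z_0}(\tau)\le\eta\}
\]
therefore has $d\tau/\tau$-measure at least $\frac\eps2\log(1/r)$. For a.e.\ $\tau\in T$, \eqref{gauss} and the Cauchy--Schwarz inequality give
\[
(1-\eta)H^+\le(P^+)^2\le H^+\int_{\{U_\tau^+>0\}}G^+_\tau .
\]
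So $\{U^-_\tau>0\}$ has $G^+_\tau$-measure at most $\eta$. Its $G_\tau^-$-measure is then at most some $\eta'=\eta'(\eta,n,c_\pm)$, which tends to $0$ with $\eta$. By \eqref{gauss}, $D^-\ge\frac12\log(1/\eta')H^-$ on $T$. Integrating \eqref{Hid}, we find
\[
H^-(\tau_1)\le M^2r^{\frac\eps4\log(1/\eta')}+E\le r^{2n+6},
\]
once $\eta$ has been fixed small enough.

Finally let $(x,t)\in Q_{8r^\eps}(z_0)$ and $\sigma=t-t_0+\tau_1$. Then $\frac34\tau_1\le\sigma\le\frac54\tau_1$ and $|x-x_0|^2\le\tau_1$, so that $\int G(\cdot-x,\sigma/c_-)^2/G^-_{\tau_1}\le C$. Formula \eqref{Pid} centered at $(x,t)$ and the Cauchy--Schwarz inequality yield
\[
u^-(x,t)\le\int U^-_{\tau_1}\,G(\cdot-x,\sigma/c_-)+E\le CH^-(\tau_1)^{1/2}+E\le r^{n+2}.\qedhere
\]
\end{proof}

\section{Dimension estimates: general solutions}

In this section $0<\eps\le1/4$, the radius $r$ is small, and $r^{\alpha_0}\le m\le1/2$. A point $z\in Q_{9/8}$ is called \emph{hot} if $u(z)\ge m/2$. A number is \emph{dyadic} if it is an integer power of $2$.

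The main step is a covering of the ice which survives through a scale at which the projection dominates. The lower bound on the radii is the source of the term $2/\gamma$.

\begin{lem}\label{cover}
There are $\delta_0,c_1\in(0,1/4)$, depending only on $n,c_\pm,M$, and a constant $C_\eps$ depending also on $\eps$, with the following property. Let $z_0=(x_0,t_0)$ be hot, let $R\le r^\eps$ be dyadic, and suppose that
\begin{equation}\label{good}
\int_{R^2}^{4R^2}\Phi_{z_0}(\tau)\,\frac{d\tau}\tau\le\delta
\end{equation}
for some $\delta\le\delta_0$. Put $I=(t_0-4R^2,t_0-R^2)$ and $\lambda=c_1\sqrt m$. Then
\[
Y=\{y\in B_{3R}(x_0):\ u(y,t)\le0\text{ for all }t\in I\}
\]
can be covered by balls with dyadic radii $R_i$ such that
\[
R_i\ge\lambda R,\qquad \sum_i(R_i/R)^{n-2+\eps}\le C_\eps\delta .
\]
\end{lem}

\begin{proof}
Let $h=H^+(4R^2)^{1/2}$. By Lemma \ref{hot}.i, we have $h\ge m/3$ and $h^2/2\le H^+\le2h^2$ on $[R^2,4R^2]$. Define
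\[
f(x)=\frac1{3R^2h}\int_Iu^+(x,t)\,dt,\qquad p=\frac1{3R^2h}\int_{R^2}^{4R^2}P^+(\tau)\,d\tau .
\]
For these $\tau$ we have $G^+_\tau\ge cR^{-n}$ on $B_{4R}(x_0)$. Jensen's inequality, \eqref{gauss} and \eqref{good} therefore give
\begin{equation}\label{H1}
R^{2-n}\int_{B_{4R}(x_0)}|\nabla f|^2+R^{-n}\int_{B_{4R}(x_0)}|f-p|^2\le\frac C{h^2}\int_{R^2}^{4R^2}D^+\frac{d\tau}\tau\le C\delta .
\end{equation}
Also $P^+\ge2^{-1/2}h\,(1-\Phi_{z_0})$ by \eqref{gauss}, so $p\ge2^{-1/2}-C\delta$. Write $f_{y,\varrho}$ for the mean of $f$ over $B_\varrho(y)$. If $\delta_0$ is small, then
\begin{equation}\label{large}
f_{y,R}\ge\tfrac12\qquad\text{for all }y\in B_{3R}(x_0).
\end{equation}

Next consider the Duvaut transform $W=\int_Iu\,dt$. Integrating \eqref{pro} in time shows that $|\Delta W|\le C$. If $y\in Y$, then $W(y)\le0$, so the mean of $W$ over $B_\varrho(y)$ is at most $C\varrho^2$. Since $u^+=u+u^-$, Lemma \ref{hot}.iii gives
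\begin{equation}\label{small}
f_{y,\varrho}\le\frac{C\varrho^2}{R^2m}+\frac{3r^{n+2}}m\le\frac14\qquad\text{for }y\in Y,\ \varrho\le2\lambda R,
\end{equation}
provided $c_1$ is small.

Fix $y\in Y$. By \eqref{large} and \eqref{small}, the differences $|f_{y,\varrho}-f_{y,\varrho/2}|$, taken over the dyadic $\varrho\in[\lambda R,R]$, add up to at least $1/4$. One of them is thus at least $c_\eps(\varrho/R)^{\eps/2}$. For that $\varrho=\varrho(y)$, Poincar\'e's inequality gives
\[
(\varrho/R)^{n-2+\eps}\le C_\eps R^{2-n}\int_{B_\varrho(y)}|\nabla f|^2 .
\]
By Vitali's lemma there is a disjoint subfamily of the balls $B_{\varrho(y)}(y)$ whose eightfold dilations cover $Y$. We sum over this subfamily and use \eqref{H1}.
\end{proof}

Lemma \ref{cover} concerns one time interval, whereas singularities may occur at many different times. The following lemma lets us trace each of them back to ice that was present at all earlier times.

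\begin{lem}\label{core}
Let $Q^*=B^*\times(t_-,t_+)\Subset Q_2$, where $B^*$ is a ball.
\begin{itemize}
\item[i.] If $B_{4\rho}(y)\subset B^*$, then $\mu^+\big(B_{3\rho}(y)\times(t_-,t_+)\big)\le|B_{4\rho}|+\mu^-(Q^*)$.
\item[ii.] If $z=(x,t)$, $Q_\rho(z)\Subset Q^*$ and $\mu^+(Q_\rho(z))>\mu^-(Q^*)$, then there is $y\in\overline{B_\rho(x)}$ such that $u(y,\cdot)\le0$ on $(t_-,t-\rho^2)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $0\le\varphi\in C_c^\infty(B^*)$. Since $\partial_t\chi=\mu^--\mu^+$ and $\chi\ge0$, for a.e.\ $t_1\in(t_-,t_+)$ we have
\begin{equation}\label{balance}
\int_{B^*\times(t_1,t_+)}\varphi\,d\mu^+\le\int\varphi\,\chi(\cdot,t_1)\,dx+\int_{Q^*}\varphi\,d\mu^- .
\end{equation}
As $\chi\le1$, this gives i.

Suppose that ii fails. By continuity, each point of $\overline{B_\rho(x)}$ has a neighborhood $O\subset B^*$ such that $u>0$, and hence $\chi=0$, on $O\times J$ for some open interval $J\subset(t_-,t-\rho^2)$. Choose a finite subcover $O_i$, with intervals $J_i$. Take $0\le\varphi_i\in C_c^\infty(O_i)$ such that $\sum\varphi_i\le1$, with equality on $B_\rho(x)$. Applying \eqref{balance} to $\varphi_i$ with $t_1\in J_i$ and summing, we get $\mu^+(Q_\rho(z))\le\mu^-(Q^*)$. This contradicts the hypothesis.
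\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{count}}]
Since $\eps$ is arbitrary, it is enough to prove, for $\eps\le1/4$, that
\begin{equation}\label{goal}
\NN(r,m)\le Cr^{-(n-2-\beta)-C(n)\eps}.
\end{equation}
We take $\alpha\le\min\{\alpha_0,\eps/(3n+7)\}$ and will decrease it once more in Step 2. Note that \eqref{hyp} implies $m\ge r^\alpha$.

\smallskip
\emph{Step 1: localization.} Take $\NN(r,m)$ disjoint cylinders of radius $r$ with centers in $S(r,m)$. By symmetry we may assume that $\osc u^+\ge m/2$ on at least half of them. Pick a hot point in the closure of each of these; the points are counted with multiplicity.

Let $s=C_1r/m$ and let $\rho\in[2s,4s)$ be dyadic, so that $\rho\le Cr^{3/4}$. By Lemma \ref{melt}, each chosen point $z$ satisfies
\begin{equation}\label{mass}
\mu^+(Q_\rho(z))\ge c\,m^{n+5}r^n>r^{n+2}.
\end{equation}
Since the original cylinders are disjoint, no point of space-time lies in more than $C(\rho/r)^{n+2}\le Cm^{-n-2}$ of the cylinders $Q_\rho(z)$.

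Let $R_0\in(r^\eps/2,r^\eps]$ be dyadic. Divide the chosen points into at most $Cr^{-(n+2)\eps}$ groups, each contained in $Q_{R_0}(z_*)$ for one of its members $z_*=(x_*,t_*)$. Fix a group $Z$ and put
\[
Q^*=Q_{6R_0}(z_*)=B^*\times(t_-,t_+).
\]
Testing the definition of $\mu^-$ with a cutoff function supported in $Q_{8R_0}(z_*)$, and using Lemma \ref{hot}.iii, we get $\mu^-(Q^*)\le CR_0^nr^{n+2}\le r^{n+2}$. By \eqref{mass} and Lemma \ref{core}.ii, to each $z=(x,t)\in Z$ we can attach a point $y_z$ with
\begin{equation}\label{yz}
|y_z-x|\le\rho,\qquad u(y_z,\cdot)\le0\ \text{ on }(t_-,t-\rho^2).
\end{equation}

\emph{Step 2: good and bad radii.} Let $\delta=\theta m^{\beta/2}$, where $\theta\le\delta_0$ is so small that
\[
C_\eps\delta\lambda^{-\beta}=C_\eps\theta c_1^{-\beta}\le\tfrac12 .
\]
Call a dyadic $R\in(\rho,R_0]$ \emph{good} for $z\in Z$ if \eqref{good} holds at $z$, and \emph{bad} otherwise. The intervals $(R^2,4R^2)$ are disjoint. By Lemma \ref{hot}.ii and \eqref{hyp}, the number of bad radii of any $z$ is at most
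\begin{equation}\label{bad}
\frac C\delta\log\frac1m\le\frac{C\alpha}\theta\log\frac1r\le\eps\log\frac1r ,
\end{equation}
where the last inequality fixes $\alpha$.

Put $d=n-2-\beta+\eps$, and let $B$ be a ball of dyadic radius $R\in(\rho,R_0]$. We claim that the set $\{y_z\in B:\ R\text{ is good for }z\}$ is covered by balls with dyadic radii $R_i$ such that
\begin{equation}\label{half}
\lambda R\le R_i<R,\qquad\sum_i(R_i/R)^d\le\tfrac12 .
\end{equation}
Among the finitely many $z$ in question, let $z_0=(x_0,t_0)$ be the \emph{earliest}. For any of them, $z=(x,t)$, we have $|y_z-x_0|<2R+\rho\le3R$ and
\[
(t_0-4R^2,t_0-R^2)\subset(t_-,t-\rho^2).
\]
By \eqref{yz}, $y_z$ belongs to the set $Y$ of Lemma \ref{cover} associated with $z_0$. That lemma and the choice of $\theta$ give \eqref{half}. Here $R_i<R$ because $C_\eps\delta\le1/2$.

If $d\le0$, then \eqref{half} forces the cover to be empty, so no $z\in Z$ has a good radius. But $(\rho,R_0]$ contains at least $\frac12\log_2(1/r)-C$ dyadic numbers, which is more than \eqref{bad} allows. Hence $\NN(r,m)=0$ in this case. From now on $d>0$.

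\smallskip
\emph{Step 3: counting in space.} Let $a=a(n)\ge2$ be such that every ball is covered by $a/2$ balls of half its radius. For a ball $B$ of dyadic radius $R\in[\lambda\rho,R_0]$ and an integer $k\ge0$, let $Y(B,k)$ be the set of $y_z\in B$ such that $z$ has at most $k$ bad radii in $(\rho,R]$. We show by induction on $R$ that $Y(B,k)$ is covered by at most
\[
a^k\Big(\frac R{\lambda\rho}\Big)^d
\]
balls of radius $\rho$.

If $R\le\rho$, one ball suffices. Let $R>\rho$. The points for which $R$ is good lie in sets $Y(B_i,k)$, where the radii of the balls $B_i$ satisfy \eqref{half}. By induction they require at most $\frac12a^k(R/\lambda\rho)^d$ balls. The points for which $R$ is bad occur only if $k\ge1$. They lie in $a/2$ sets $Y(B',k-1)$ with $B'$ of radius $R/2$, so they also require at most $\frac12a^k(R/\lambda\rho)^d$ balls. This closes the induction.

All the points $y_z$ lie in $B_{2R_0}(x_*)$, and $\lambda\rho\ge cr$. In view of \eqref{bad}, they are covered by at most $Cr^{-d-\eps\log a}$ balls of radius $\rho$.

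\smallskip
\emph{Step 4: counting in time.} Let $B_\rho(y)$ be one of these balls, and suppose that it contains $y_z$ for exactly $q\ge1$ points $z\in Z$. The corresponding cylinders $Q_\rho(z)$ lie in $B_{3\rho}(y)\times(t_-,t_+)$. By \eqref{mass}, the overlap bound and Lemma \ref{core}.i,
\[
c\,q\,m^{n+5}r^n\le Cm^{-n-2}\big(\rho^n+r^{n+2}\big).
\]
Thus $q\le Cm^{-3n-7}\le Cr^{-\eps}$. Multiplying by the number of balls and by the number of groups gives \eqref{goal}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main} and Corollary \ref{times}}]
By translation and scaling, it suffices to consider the points in $Q_1$ of a solution in $Q_2$. The set $S(r,m)$ is covered by $\NN(r,m)$ cylinders of radius $2r$. Let $r_j=2^{-j}$, and suppose that $(r_j,m_j)$ satisfies \eqref{hyp} for large $j$. By Theorem \ref{count}, the set
\[
S=\bigcap_{J}\bigcup_{j\ge J}S(r_j,m_j)
\]
has parabolic dimension at most $n-2-\beta+\eps$, and it is empty if this number is negative.

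With $\beta=0$ and $m_j=r_j^\alpha$ we have $\Sigma\cap Q_1\subset S$. With $\gamma'>\gamma$, $\beta<2/\gamma'$ and $m_j=|\log r_j|^{-\gamma'}$ we have $\Sigma_\gamma\cap Q_1\subset S$. Letting $\eps\to0$, $\gamma'\to\gamma$ and $\beta\to2/\gamma$ proves the theorem.

For the first choice of $m_j$, the projection of $S$ need not contain every exceptional time, so we argue directly. The times $t$ such that $B_1\times\{t\}$ meets $S(r_j,r_j^\alpha)$ are covered by $r_j^{-(n-2)-\eps}$ intervals of length $8r_j^2$. The times for which this happens for infinitely many $j$ therefore form a set of dimension at most $(n-2+\eps)/2$. At all other times in $(-1,1)$ we have $u(\cdot,t)\in C^{0,\alpha}(B_1)$. Letting $\eps\to0$ proves the corollary.
\end{proof}

\begin{rem}
These results concern the temperature. We do not claim that $\Sigma$ is closed, that the free boundary is smooth outside $\Sigma$, or that the bound $1/2$ in Corollary \ref{times} is sharp.
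\end{rem}

\section{Dimension estimates: extremal solutions}

Here we prove Theorem \ref{sharp}. The examples are nonnegative, so $c_-$ plays no role. The substitution $u\mapsto c_+^{-1}u(\sqrt{c_+}\,x,t)$ allows us to assume $c_+=1$.

\subsection{Melting cylinders}

\begin{proof}[\textbf{Proof of Theorem \ref{sharp} for $\Sigma$}]
By \cite{HV} (see also \cite{HR}), there is a nonnegative planar solution whose ice at time $-\tau$ is a disc centered at the origin with radius \eqref{disc}. We continue it past $t=0$ by the heat equation. Test \eqref{pro} over the time interval $(-\tau,0)$ with a cutoff function supported in $B_{2\sqrt\tau}$ and equal to $1$ on $B_{\sqrt\tau}$. This gives
\[
\lambda(\tau)^2\le C\tau\sup_{Q_{2\sqrt\tau}}u .
\]
Since $u(0,0)=0$ and $\lambda(\tau)^2/\tau=\tau^{o(1)}$, the origin belongs to $\Sigma$. After adding $n-2$ dummy variables, $\Sigma$ contains an $(n-2)$-dimensional plane in $\{t=0\}$. Theorem \ref{main} gives equality of the dimensions.
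\end{proof}

\subsection{Melting Cantor sets}

Let $n\ge3$, $\gamma\ge2/(n-2)$ and $d=n-2-2/\gamma$. Fix a compact set $K\subset B_1$ of Hausdorff dimension $d$ such that, for all $x$ and all $0<\ell\le R$,
\begin{equation}\label{K}
K\cap B_R(x)\text{ is covered by at most }C(R/\ell)^d\text{ balls of radius }\ell .
\end{equation}
One can take a point if $d=0$, and otherwise a product of $n$ copies of a self-similar Cantor set of dimension $d/n$. We construct a solution whose ice shrinks to $K$ at time $0$.

\begin{proof}[\textbf{Proof of Theorem \ref{sharp} for $\Sigma_\gamma$}]
Fix a continuous function $g\not\equiv0$ on $\RR^n$ with $0\le g\le1$ and $g=0$ on $B_2$. A parameter $\kappa\in(0,1)$ will be chosen at the end. Constants now depend on $n$, $\gamma$, $K$ and $g$, but not on $\kappa$.

\smallskip
\emph{Step 1: the construction.} We look for a function $u$ on $\RR^n\times[-1,\infty)$. For $y\in\RR^n$, $x\in K$ and $0<\tau\le1$, define
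\[
P(y,\tau)=\int u(\xi,-\tau)\,G(y-\xi,\tau)\,d\xi ,
\]
\[
A(x,\tau)=\begin{cases}1,&\tau\ge1/4,\\[2pt]
\displaystyle\max\Big\{4\tau,\ \sup_{y\in\RR^n}\frac{P(y,4\tau)}{1+|x-y|^2/\tau}\Big\},&\tau<1/4,\end{cases}
\]
\[
\lambda(x,\tau)=\big(\kappa\tau A(x,\tau)\big)^{1/2},\qquad
E_\tau=\bigcup_{x\in K}\overline{B_{\lambda(x,\tau)}(x)},\qquad E_0=K .
\]
We require that $u(\cdot,-1)=g$, that $u=0$ on $\mathcal E=\bigcup_{0\le\tau\le1}E_\tau\times\{-\tau\}$, and that $u$ be bounded and caloric outside $\mathcal E$.

The definition is not circular, because $E_\tau$ depends only on $u(\cdot,-4\tau)$. We solve the Dirichlet problem by Perron's method up to the times $-4^{-j}$, $j=1,2,\dots$, and finally for all times. We use the criterion of Effros and Kazdan \cite{EK}: a boundary point $(y,t)$ is regular if the complement of the domain contains a set
\[
\{(y+\sqrt\sigma\,\xi,\ t-\sigma):\ \xi\in B,\ 0<\sigma<\sigma_0\},\qquad B\text{ a ball}.
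\]

Suppose that at some stage $A$ is continuous, nondecreasing in $\tau$ and at most $1$. Then each point of $E_\tau$, $0<\tau<1$, lies in a closed ball which is contained in $E_\sigma$ for all $\sigma\ge\tau$. The criterion applies, so $u$ is continuous and subcaloric, with $0\le u\le1$. Hence $P$ is continuous and nondecreasing in $\tau$, and $A$ has the same three properties at the next stage.

For $x\in K$ we have $P(x,0^+)=0$. Otherwise $\lambda(x,\tau)/\sqrt\tau$ would be bounded below. The point $(x,0)$ would then be regular, which forces $P(x,0^+)=0$ after all. As at the end of the proof of Lemma \ref{hot}, $u^2\le CP(x,\tau)$ in $Q_{\sqrt\tau/2}(x,0)$. So $u$ is also continuous at the points of $K\times\{0\}$.

The measure $\mu=(\Delta-\partial_t)u\ge0$ is supported in $\mathcal E$ and charges no time slice. Since $u$ is bounded and subcaloric, $\nabla u\in L^2_{\rm loc}$.

\smallskip
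\emph{Step 2: a multiple of $u$ solves \eqref{pro}.} We show that the spatial projection of the restriction of $\mu$ to $\{-1/4<t<0\}$ has density at most $C/\kappa$.

Let $x\in K$, $\sigma\le1/4$ and $\lambda=\lambda(x,\sigma)$, so that $\lambda^2\le\sigma$. If $|\xi-x|\le2\sqrt\sigma$ and $2\sigma\le\sigma'\le3\sigma$, then $G(\xi-\cdot,\sigma')\le CG(x-\cdot,4\sigma)$. Therefore
\[
u\le CP(x,4\sigma)\le CA(x,\sigma)\qquad\text{in }B_{2\sqrt\sigma}(x)\times[-2\sigma,-\sigma].
\]
Also $u=0$ in $B_\lambda(x)\times[-2\sigma,-\sigma]$. In $(B_{2\lambda}(x)\setminus B_\lambda(x))\times(-\sigma-\lambda^2,-\sigma]$, compare $u$ with the caloric function which vanishes on the inner wall and equals $CA(x,\sigma)$ on the rest of the parabolic boundary. Together with the preceding bound, this gives
\[
u(\xi,-\sigma)\le C\,\frac{A(x,\sigma)}{\lambda(x,\sigma)}\,\big(|\xi-x|-\lambda(x,\sigma)\big)^+\qquad\text{for }|\xi-x|\le2\sqrt\sigma .
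\]
Since $A$ is nondecreasing, $2\lambda\,d\lambda\ge\kappa A\,d\sigma$ as measures in $\sigma$. Hence
\begin{equation}\label{quad}
\int_\tau^{1/4}u(\xi,-\sigma)\,d\sigma\le\frac C\kappa\Big[\big(|\xi-x|-\lambda(x,\tau)\big)^+\Big]^2\qquad\text{for }|\xi-x|\le2\sqrt\tau .
\end{equation}

Fix $\tau_*\in(0,1/4)$ and a closed ball $B$ of radius $\varrho\le\sqrt{\tau_*}/3$ which meets $E_{1/4}$. Let $\tau$ be the smallest number in $[\tau_*,1/4]$ such that $B$ meets $E_\tau$. Then $\mu$ vanishes on $B\times(-\tau,-\tau_*)$. For some $x\in K$ we have $|\xi-x|\le\lambda(x,\tau)+3\varrho\le2\sqrt\tau$ for all $\xi$ in the doubled ball $2B$. Let $\varphi$ be a standard cutoff function between $B$ and $2B$. By \eqref{quad},
\[
\mu\big(B\times(-\tfrac14,-\tau_*)\big)\le\int|\Delta\varphi|\int_\tau^{1/4}u(\xi,-\sigma)\,d\sigma\,d\xi+\int\varphi\,u(\cdot,-\tfrac14)\le\frac C\kappa\,\varrho^n .
\]
Letting $\varrho\to0$ and then $\tau_*\to0$ proves that the density is at most $\Lambda:=C/\kappa$.

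For $0<\tau<1/4$, let $\Lambda\chi(\cdot,-\tau)$ be the density of the spatial projection of the restriction of $\mu$ to $\{-\tau<t<0\}$. For $t\ge0$ let $\chi=0$. Then $0\le\chi\le1$, $\chi$ vanishes outside $\mathcal E$, and $\partial_t\chi=-\mu/\Lambda$. Thus $(u/\Lambda,\chi)$ solves \eqref{pro} in $\RR^n\times(-1/4,\infty)$.

\smallskip
\emph{Step 3: the projection decays slowly.} Fix $x\in K$. For $j\ge1$ put $\tau_j=4^{-j}$, $p_j=P(x,\tau_j)$, $A_j=A(x,\tau_j)$ and
\[
I_j=\int_{\{\tau_{j+1}<\sigma<\tau_j\}}\Big(1+\frac{|x-\xi|}{\sqrt\sigma}\Big)G(x-\xi,\sigma)\,d\mu(\xi,-\sigma).
\]
By the definition of $A$,
\[
A(x',\tau)\le2\big(1+|x-x'|^2/\tau\big)A(x,\tau)\qquad\text{for }x'\in K.
\]
So for each integer $q\ge1$, the set $E_{\tau_j}\cap B_{q\sqrt{\tau_j}}(x)$ lies within distance
\[
\ell=\sqrt{\tau_j}\,\min\{1,\ Cq(\kappa A_j)^{1/2}\}
\]
of $K\cap B_{2q\sqrt{\tau_j}}(x)$. By \eqref{K}, its volume is at most $Cq^n(\kappa A_j)^{(n-d)/2}\tau_j^{n/2}$. We sum over $q$ against the Gaussian weight and use the density bound of Step 2. Since $(n-d)/2=1+1/\gamma$, we get
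\begin{equation}\label{Ij}
I_j\le C\kappa^{1/\gamma}A_j^{1+1/\gamma}\le C\kappa^{1/\gamma}A_j .
\end{equation}

Since $u$ is bounded on the whole space, the projection identity \eqref{Pid} holds without a cutoff and without an error:
\begin{equation}\label{exact}
P(y,\tau')-P(y,\tau)=\int_{\{\tau<\sigma<\tau'\}}G(y-\xi,\sigma)\,d\mu(\xi,-\sigma),\qquad\tau<\tau' .
\end{equation}
In particular,
\begin{equation}\label{drop}
p_j-p_{j+1}\le I_j .
\end{equation}
To estimate $A_j$, we note that the inequality $1-e^{-s}\le s$ gives
\[
G(x-\xi,\sigma)-G(y-\xi,\sigma)\le G(x-\xi,\sigma)\,\frac{|x-y|^2+2|x-y||x-\xi|}{4\sigma}.
\]
For $j\ge2$, apply \eqref{exact} at $x$ and at $y$, with $\tau=\tau_{j-1}$ and $\tau'=\tau_1$. As $|\nabla P(\cdot,\tau_1)|\le C$, we obtain
\[
P(y,\tau_{j-1})\le p_{j-1}+C\Big(1+\frac{|x-y|^2}{\tau_j}\Big)\Big(2^{-j}+\sum_{i<j}2^{i-j}I_i\Big).
\]
Together with \eqref{Ij}, this yields
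\begin{equation}\label{Aj}
A_j\le p_{j-1}+C2^{-j}+C\kappa^{1/\gamma}\sum_{i<j}2^{i-j}A_i .
\end{equation}

Comparison with the solution of the Dirichlet problem outside $B_2$ gives $p_1\ge c$. We claim that, for a large constant $C_2$ and then a small $\kappa$,
\begin{equation}\label{ind}
A_j\le C_2p_j,\qquad p_{j+1}\ge\tfrac34p_j\qquad\text{for all }j\ge1 .
\end{equation}
By \eqref{Ij} and \eqref{drop}, the first inequality implies the second when $\kappa^{1/\gamma}C_2$ is small. The first holds for $j=1$, since $A_1=1$. Suppose that \eqref{ind} holds for all $i<j$. Then $p_i\le(4/3)^{j-i}p_j$ for $i<j$, and in particular $2^{-j}\le Cp_j$. So \eqref{Aj} gives
\[
A_j\le\big(C+C\kappa^{1/\gamma}C_2\big)p_j\le C_2p_j ,
\]
which proves the claim.

By \eqref{Ij}, \eqref{drop} and \eqref{ind}, we have $p_j-p_{j+1}\le Cp_{j+1}^{1+1/\gamma}$. Hence $p_{j+1}^{-1/\gamma}-p_j^{-1/\gamma}\le C$, and $p_j\ge cj^{-\gamma}$. Since $u(x,0)=0$ and $0\le u\le1$, for small $r$ we conclude that
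\[
\osc_{Q_r(x,0)}u\ge P(x,r^3)-Ce^{-c/r}\ge c\,|\log r|^{-\gamma}.
\]
Therefore $K\times\{0\}\subset\Sigma_\gamma$ for the solution $u/\Lambda$, and Theorem \ref{main} shows that $\dpar\Sigma_\gamma=d$.
\end{proof}

\begin{rem}
In these examples $\chi$ may take values strictly between $0$ and $1$ on the ice, as the weak formulation allows. We do not know whether the non-integer dimensions are attained by solutions without such a mushy region.
\end{rem}

\end{document}
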